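# Left-orderable surgeries on positive braid knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r$-surgery on a nontrivial positive braid knot of genus $g$ has left-orderable fundamental group for every rational $r<2g-1$. This is the range predicted by the L-space conjecture, and the same holds for all positive fibered knots. It follows that the full L-space conjecture holds for all surgeries on Berge knots and on $(1,1)$ L-space knots. We also prove left-orderability for $|r|<1$ for every nontrivial fibered knot and, granting the Gabai–Mosher theorem, for $|r|<1/2$ for every nontrivial knot.

## 1. Introduction

The L-space conjecture [BGW, J] says that three properties of a closed orientable irreducible 3-manifold are equivalent: it is not an L-space, it has a co-oriented taut foliation, and its fundamental group is left-orderable (the manifold is *LO*).

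Let $K\subset S^3$ be a nontrivial knot of genus $g$, and let $K(r)$ denote surgery with slope $r\in\mathbb Q$. If $K$ is an L-space knot, then $K(r)$ is an L-space exactly when $r\ge 2g-1$ [OS2]. For L-space knots and for positive braid knots, the conjecture predicts foliations and orders for all $r<2g-1$.

### Previous results

For positive braid knots with $g\ge2$, Krishna [K] constructed taut foliations for $r<g+1$. Nie [N2] then reached the full range $r<2g-1$. Li and Roberts [LR] showed that every nontrivial knot has an interval of foliated surgeries around $0$.

Much less was known about orders.

- Culler–Dunfield [CuD] and Herald–Zhang [HZ] found intervals of LO surgeries under hypotheses on the Alexander polynomial.
- Boyer, Gordon and Hu [BGH2] treated all surgeries on composite knots. For an arbitrary nontrivial knot, they treated all but at most four of the slopes with numerator $1$ or $2$.
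- Zung [Zu] and Zhao [Zh] treated pseudo-Anosov monodromies whose invariant foliations are co-orientable. For such a knot with degeneracy slope $d>0$, Zhao obtains $r\le d/2$. This completed the conjecture for surgeries on the $(-2,3,2q+1)$-pretzel knots.

### New results

A knot is *positive* if it has a diagram with only positive crossings. Positive braid knots are positive and fibered.

**Theorem A.** *If $K$ is a nontrivial positive fibered knot, then $K(r)$ is LO for every $r<2g-1$.*

With Nie's theorem, this shows that every non-L-space surgery on a positive braid L-space knot is both foliated and LO.

If a hyperbolic fibered knot has positive fractional Dehn twist coefficient, that coefficient is $1/d$ for an integer $d\ge 2$, the *degeneracy slope* [KR1, Theorem 4.5]. All hyperbolic L-space knots are of this kind [Ni, H, HKM].

**Theorem B.** *Let $K$ be a hyperbolic fibered knot with fractional Dehn twist coefficient $1/d>0$.*

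1. *$K(r)$ is LO for all $r<d/2$, and in particular for all $r<1$.*
2. *If $d\ge 2g$, then $K(r)$ is LO for all $r<2g-1$.*
3. *If $d\le 2g-2$, then $K(r)$ is LO for all $r>2g-1$.*

For example, the census knot $o9_{19364}$ has $g=14$ and $d=48$. Part 2 settles the slopes $24<r<27$ left open in [Zh].

**Corollary C.** *The L-space conjecture holds for every irreducible surgery on:*

1. *a positive knot that is an L-space knot of tunnel number one, in particular any $(1,1)$ L-space knot;*
2. *a hyperbolic L-space knot of tunnel number one with $d\ne 2g-1$;*
3. *a Berge knot.*

**Theorem D.** *If $K$ is a nontrivial fibered knot, then $K(r)$ is LO for all $|r|<1$. Granting (GM) below, $K(r)$ is LO for every nontrivial knot $K$ and all $|r|<1/2$.*

Here (GM) is the following case of the Gabai–Mosher theorem.

> **(GM)** The complement of a hyperbolic knot carries a pseudo-Anosov flow whose degeneracy slope is not the longitude.

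It comes from applying that theorem to Gabai's finite depth foliation meeting the boundary in longitudes [G]. The Gabai–Mosher theorem is widely used, but its proof has only partly appeared in print [M, LT]. We use it only for the second sentence of Theorem D.

We do not prove that $d\ge2g$ for every hyperbolic L-space knot. By Theorem B, that inequality would give the predicted orders for all of them.

### Method

The core of the surgery is a closed orbit of a flow, with $p$ stable prongs. We rearrange the prongs so that they wind $w$ times around the orbit, and choose $w$ to make an Euler class vanish.

For $\gcd(w,p)=1$, this rearrangement is a version of the *recalibration* of Boyer–Gordon–Hu [BGH1], which extends the flipping construction of Calegari–Dunfield [CaD]. There are three new ingredients.

- We give a formula for the rearranged order that keeps track of the Euler class.
- When $\gcd(w,p)>1$, different prongs collide. We resolve the collisions after lifting to a line, giving up invariance under the deck translation. This is what yields every slope in an interval.
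- We use the resulting actions to prove $d\ge 2g$ for positive knots.

## 2. An ordering theorem in the plane

### 2.1. Star systems

Let $O$ be an oriented plane and let $p\ge2$. A *star* at $e\in O$ is a union of $p$ properly embedded rays from $e$, called *prongs*, that meet only at $e$. The $p$ components of its complement are the *sectors at $e$*.

Let $C\subset O$ be nonempty, closed and discrete, and put $\Omega=O\setminus C$. Suppose we are given pairwise disjoint stars at the points of $C$. Their union may be dense. A *transversal* is a path in $\Omega$ that meets each star at most once, and that passes from one sector to another whenever it meets a star at an interior point of the path. The stars form a *star system* if the following holds.

> **(S)** Any two prongs are joined by a finite concatenation of paths in $\Omega$, each of which is a transversal or meets at most one star.

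By convention, a prong at $e$ *lies in* the sector at $e$ on its counterclockwise side. Thus every prong lies in exactly one sector at each point of $C$. We will repeatedly use a nesting property.

> **(N)** Let $c\neq e$, and let $\sigma$ be the sector at $e$ containing $c$. Every prong at $e$, and every prong not lying in $\sigma$, lies in the sector at $c$ containing $e$.

This holds because $O\setminus\sigma$ is connected and misses the star at $c$.

### 2.2. Two ways to lift a prong

For $x\in\mathbb R$, put $[x]=x$ if $x\in\mathbb Z$, and $[x]=\lfloor x\rfloor+\frac12$ otherwise. For a function $D$ of two variables, write
$$\partial D(a,b,z)=D(a,b)+D(b,z)+D(z,a).$$

**Lifts at infinity.** Lift the ends of the prongs to the universal cover of the end of $O$. These lifts $\hat a$ are totally ordered in the counterclockwise direction. Let $T$ be the deck translation by one positive turn. Define
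$$D_0(\hat a,\hat b)=\begin{cases}k&\text{if }\hat b=T^k\hat a,\\ k+\frac12&\text{if }T^k\hat a<\hat b<T^{k+1}\hat a.\end{cases}$$
For three distinct prongs, $\partial D_0$ is $\frac12$ or $-\frac12$ according as they are in counterclockwise or clockwise order. It is $0$ if two of the prongs coincide.

For each $e\in C$, number the lifts $\hat a$ of the prongs at $e$ consecutively by integers $j_e(\hat a)$, in increasing order. Then $j_e(T\hat a)=j_e(\hat a)+p$.

**Lifts to the universal cover $\widetilde\Omega$.** Let $N=\pi_1(\Omega)$. For $\nu\in N$, let $W_e(\nu)$ be its winding number about $e$. This vanishes for all but finitely many $e$. Put $W=\sum_e W_e$.

For each $e$, fix a lift of the inclusion $\Omega\subset O\setminus\{e\}$ to universal covers. In the universal cover of $O\setminus\{e\}$, number the lifted sectors at $e$ consecutively by $\mathbb Z$, counterclockwise. Let $\tilde a\subset\widetilde\Omega$ be a lift of any prong, with its center removed. Let $i_e(\tilde a)$ be the number of the sector in which its image lies. Then
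$$i_e(\nu\tilde a)=i_e(\tilde a)+pW_e(\nu).\tag{1}$$

**Lemma 2.1.** *If $p\geq3$, then for any $\tilde a,\tilde b$ we have $|i_e(\tilde b)-i_e(\tilde a)|\le1$ for all but finitely many $e$.*

*Proof.* Let $\alpha,\beta$ be transversals. We claim that at most two stars are crossed by $\alpha$ in one prong and by $\beta$ in a different prong.

Suppose there are three, at $e_1,e_2,e_3$ in order along $\alpha$. The stars at $e_1$ and $e_3$ lie in the two sectors at $e_2$ adjacent to the prong crossed by $\alpha$. So $\beta$ passes between these same two sectors when it crosses the star at $e_2$. Since $p\ge3$, two sectors share at most one prong. This is a contradiction.

It follows that a path as in (S) meets at most one prong of all but finitely many stars. Lift such a path to one from $\tilde a$ to some $\nu\tilde b$. For almost all $e$, its image in the universal cover of $O\setminus\{e\}$ meets at most one lifted prong at $e$. Now apply (1). ∎

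### 2.3. Marks

Fix an integer $w$ with $0<w<p$. A *mark* is a pair $a=(\tilde a,\hat a)$ of lifts of the same prong, modulo the relation
$$(\tilde a,\hat a)\sim\bigl(\nu\tilde a,\;T^{(1-w)W(\nu)}\hat a\bigr),\qquad \nu\in N.\tag{2}$$
Let $L$ be the set of marks, and let $L_e$ be the set of marks over prongs at $e$. The marks over one prong form a free $T$-orbit. A mark *lies in* a sector if its prong does.

Fix a lift $\tilde e$ of the puncture $e$, that is, a component of the preimage in $\widetilde\Omega$ of a small punctured disc about $e$. Represent each $a\in L_e$ so that $\tilde a$ issues from $\tilde e$, and define its *height* by
$$h(a)=\frac{j_e(\hat a)+(w-1)\,i_e(\tilde a)}{p}.\tag{3}$$
By (1) and (2), this is well defined. Changing $\tilde e$ or the numberings adds a constant to $h$ on $L_e$.

We have $h(Ta)=h(a)+1$. Advancing both lifts to the next prong adds $w/p$ to the height. In particular, each nonempty level set of $h$ on $L_e$ has $\gcd(w,p)$ elements.

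A *symmetry* is an orientation-preserving homeomorphism of $O$ preserving the star system, together with lifts to $\widetilde\Omega$ and to the universal cover of the end. Conjugation by a symmetry preserves $W$. So symmetries act on $L$, and they preserve height differences.

**Theorem 2.2.** *Give each $L_e$ a total order in which $h(a)<h(b)$ implies $a<b$. These local orders extend to a total order on $L$ that is invariant under every symmetry preserving the local orders, and that satisfies:*

> $(*)$ *For all $b\in L$ and $e\in C$, there is a greatest element $\pi_e(b)\in L_e$ with $\pi_e(b)\le b$, and it lies in the same sector at $e$ as $b$.*

*Proof.* For marks $a,b$, put $n_e=i_e(\tilde b)-i_e(\tilde a)$. Call $e$ a *tie* for $(a,b)$ if
$$n_e\not\equiv0\quad\text{and}\quad wn_e\equiv0\pmod p.$$
This depends only on the sectors at $e$ in which $a$ and $b$ lie. There are no ties if $p=2$, and $e$ is not a tie if $|n_e|\le1$. By Lemma 2.1, each pair has finitely many ties. If distinct marks of $L_e$ have equal height, then $e$ is a tie for them.

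**Step 1: an initial order.** For integers $i,i'$, put
$$f(i)=\frac{wi}{p}+\frac{i\bmod p}{p^2},\qquad \eta(i,i')=[f(i')-f(i)]-\Bigl[\frac{i'-i}{p}\Bigr],$$
where $i\bmod p\in\{0,\dots,p-1\}$. Then
$$f(i')-f(i)=\frac{w(i'-i)}p+\varepsilon,\qquad |\varepsilon|<\frac1p,$$
with $\varepsilon=0$ exactly when $i\equiv i'\pmod p$. Consequently:

- $\eta$ is integer-valued and antisymmetric, and $\eta(i,i'+p)=\eta(i,i')+w-1$;
- $\eta(i,i')=0$ if $|i'-i|\le1$, and $\eta$ vanishes identically if $p=2$;
- if $e$ is not a tie, then $\eta(i_e(\tilde a),i_e(\tilde b))=[wn_e/p]-[n_e/p]$.

Define
$$D(a,b)=D_0(\hat a,\hat b)+\sum_{e\in C}\eta\bigl(i_e(\tilde a),i_e(\tilde b)\bigr).\tag{4}$$
The sum is finite by Lemma 2.1. Changing the representative of $b$ as in (2) changes the first term by $(1-w)W(\nu)$ and the sum by $(w-1)W(\nu)$. So $D$ is a well-defined antisymmetric function on $L\times L$. We have $D(a,T^ka)=k$, and $D(a,b)\in\mathbb Z+\frac12$ for marks over different prongs. On pairs without ties, $D$ is independent of the numberings, so it is invariant under all symmetries.

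Say that $e$ *splits* a triple of marks if they lie in three different sectors at $e$. By (N), at most one point of $C$ splits a given triple. The quantity $\partial\eta(i,i',i'')$ depends only on the residues modulo $p$, and it vanishes if two residues agree. Hence $\partial D=\partial D_0$ on a triple that is not split.

If $e$ splits a triple, the cyclic order of the three prongs at infinity is that of their sectors at $e$. So $\partial D_0$ cancels the contribution of the terms $-[(i'-i)/p]$ at $e$. What remains is the contribution of the terms $[f(i')-f(i)]$, which is $\pm\frac12$. Thus in all cases
$$|\partial D|\le\tfrac12.$$

Declare $a<_0b$ if $D(a,b)>0$. If $a<_0b<_0z$, then
$$D(a,z)\ge D(a,b)+D(b,z)-\tfrac12>0.$$
So $<_0$ is a total order.

For $a,b\in L_e$, choose representatives issuing from the same $\tilde e$. Only the term at $e$ contributes to the sum in (4). The differences of $j_e$ and of $i_e$ are congruent modulo $p$, so
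$$D(a,b)=[h(b)-h(a)+\varepsilon],\qquad|\varepsilon|<1/p.$$
Thus $<_0$ is compatible with height on $L_e$.

To check $(*)$, let $b\notin L_e$. Choose $a\in L_e$ in the same sector at $e$ as $b$, with $D(a,b)=\frac12$. We show that every $a'\in L_e$ with $a'>_0a$ satisfies $a'>_0b$. This is clear if $a'=T^ka$. Otherwise the prongs of $a,b,a'$ are distinct and in counterclockwise order, and no point splits them. Then $\partial D(a,b,a')=\frac12$, which gives $D(b,a')=D(a,a')>0$. Hence $a=\pi_e(b)$.

**Step 2: imposing the local orders.** Call a total order on $L$ *admissible* if it satisfies $(*)$ and agrees with $<_0$ on all pairs without ties. We construct an admissible order extending the prescribed local orders.

Enumerate $C=\{e_1,e_2,\dots\}$. Suppose $<_{k-1}$ is admissible and compatible with height on each $L_c$, and put $e=e_k$. By $(*)$, the set $L$ is partitioned into intervals $\pi_e^{-1}(a)$ for $a\in L_e$. Call these *blocks*. The block of $a$ has least element $a$, and all its marks lie in the same sector at $e$ as $a$.

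Define $<_k$ by keeping the order within each block and ordering the blocks by the prescribed order on $L_e$. Only blocks of equal height change relative position. So a pair changes order only if $e$ is a tie for it. In particular, the order on the marks in any one sector at $e$ is unchanged, and so is the order on $L_c$ for $c\ne e$.

Property $(*)$ still holds at $e$. Let $c\ne e$, and let $\sigma$ be the sector at $e$ containing $c$. If $b$ lies in $\sigma$, its comparisons with $L_c$ are unchanged, so $(*)$ holds for $b$ and $c$.

If $b$ does not lie in $\sigma$, let $a$ be the least mark of $L_e$ that lies in $\sigma$ and satisfies $a>_kb$. It exists because the marks of $L_e$ in $\sigma$ form a $T$-orbit. All of $L_c$ is contained in blocks lying in $\sigma$, so no element of $L_c$ is between $b$ and $a$. Hence $\pi_c(b)$ exists and equals $\pi_c(a)$. By (N), $a$ and $b$ lie in the same sector at $c$. Thus $<_k$ is admissible.

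Each pair has finitely many ties, so the orders $<_k$ stabilize on each pair and define a total order. For fixed $b$ and $c$, the pairs $(a,b)$ with $a\in L_c$ have only finitely many ties altogether, because $L_c$ lies over finitely many prongs. So $(*)$ holds in the limit. The limit order is admissible and extends the local orders.

**Step 3: uniqueness.** We show that any two admissible extensions of the local orders agree on a pair $(a,b)$, by induction on its number of ties. If there are none, this holds by definition.

Otherwise let $e$ be a tie. Then $a$ and $b$ lie in different sectors at $e$. By $(*)$,
$$a<b\iff\pi_e(a)<\pi_e(b).$$
It suffices to show that $\pi_e(a)$, and likewise $\pi_e(b)$, is the same in both orders.

Let $\sigma$ be the sector at $e$ in which $a$ lies. By $(*)$, $\pi_e(a)$ is determined by comparing $a$ with the marks $a'\in L_e$ lying in $\sigma$. The point $e$ is not a tie for $(a,a')$. If $c\neq e$ is a tie for $(a,a')$, then $c\in\sigma$ by (N). Applying (N) again, $a'$ and $b$ lie in the same sector at $c$, so $c$ is a tie for $(a,b)$. Thus $(a,a')$ has fewer ties than $(a,b)$, and induction applies.

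Finally, a symmetry preserving the local orders carries an admissible extension to an admissible extension. By uniqueness, it preserves the order. ∎

## 3. From flows to orders

Let $M$ be the exterior of $K$. Put $\Gamma=\pi_1(M)$ and $P=\pi_1(\partial M)=\langle\mu,\lambda\rangle$.

Call a flow on $M$ *adapted*, with degeneracy class $0\ne\delta\in H_1(\partial M)$, if the following holds for every slope $s$ with $p=|\delta\cdot s|\ge2$. Collapsing $\partial M$ along curves of slope $s$ gives a flow on $Y=M(s)$, up to reparametrization, with the core as a closed orbit, and:

**(a)** The universal cover of $Y$ is $O\times\mathbb R$, where $O$ is a plane and the orbits are the vertical lines.

**(b)** The lifts of the core form the set $C\subset O$ of centers of a $\pi_1(Y)$-invariant star system with $p$ prongs per star.

Given (a) and (b), the universal cover of the interior of $M$ is $\widetilde\Omega\times\mathbb R$. So $\Gamma$ acts on $\widetilde\Omega$, and $N=\ker(\Gamma\to\pi_1Y)$. The group $P$ fixes a lift $\tilde c$ of a puncture $c$. We also require:

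**(c)** Each $\gamma\in P$ shifts the lifted prongs at $\tilde c$ by $\iota(\gamma)$, where $\iota$ is the homomorphism $\gamma\mapsto\pm\,\delta\cdot\gamma$.

By (a), $Y$ is irreducible and aspherical. Since $M(\mu)=S^3$, it follows that
$$\iota(\mu)\in\{0,\pm1\}.\tag{5}$$

**Lemma 3.1.** *The following flows are adapted:*

1. *a pseudo-Anosov flow on the knot complement, blown up along $K$;*
2. *the suspension of the Nielsen–Thurston representative of the monodromy, if $K$ is fibered, prime, and not a torus knot.*

*Proof.* (1) Let $\delta$ be the degeneracy locus. By Fried's surgery [F], the induced flow on $Y$ is pseudo-Anosov, and the core has $p$ stable prongs; see also [BGH1, §3.1]. Property (a) is [FM, Proposition 4.2].

Take as stars the stable leaves through $C$. We use three standard facts about the orbit space: leaves are properly embedded, a leaf contains at most one lift of a closed orbit, and a stable and an unstable leaf meet at most once. So the stars are disjoint, and unstable segments avoiding $C$ and the singular points are transversals. Paths made of stable and unstable segments give (S). The lifted prongs at $\tilde c$ correspond to the lifts of the degeneracy curves to the universal cover of $\partial M$, which gives (c).

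(2) By (1), we may assume that $K$ is a satellite. Let $X$ be the JSJ piece containing $\partial M$. Since $K$ is prime, $X$ is hyperbolic or a cable space. The rest of $M$ consists of mapping tori. Each has universal cover $\Sigma\times\mathbb R$, with vertical orbits, where $\Sigma$ is a simply connected surface bounded by lines.

We show that the universal cover of $X(s)$ has the same form, and we construct stars in its orbit space. Gluing all these orbit spaces along their boundary lines, in the pattern of the Bass–Serre tree, then gives the plane $O$ in (a). The other pieces contain no stars. So for (S) it suffices to work in the orbit space of $X(s)$, provided each boundary line can be reached by a transversal.

Suppose $X$ is hyperbolic. Collapse its other boundary tori along slopes meeting their degeneracy loci at least twice. This gives a closed manifold with a pseudo-Anosov flow and orbit plane $O'$. The orbit space for $X(s)$ is the universal cover of $O'$ blown up at the lifts of the new cores. The stars from (1) avoid the blown-up points, so they lift homeomorphically. Transversals lift to transversals, and initial segments of unstable prongs reach the boundary lines. Property (c) holds as before.

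Suppose $X$ is a cable space. Its flow is the Seifert fibration, and we let $\delta$ be the fiber class. Then $X(s)$ fibers over a disc with two cone points, one of order $p$ corresponding to the core. The orbit space is the universal cover of this orbifold. Choose an embedded ray that starts at the cone point of the core, avoids the other cone point, enters a collar of the boundary, and then spirals monotonically onto the boundary. Its preimage is a family of disjoint stars satisfying (c).

These stars are locally finite away from the boundary. The prongs of one star approach different boundary lines, since a finite cone group meets an infinite cyclic boundary group trivially. Hence radial arcs in the collars are transversals, and (S) follows. ∎

Fix an adapted flow, a slope $s$ with $p\ge2$, an orientation of $O$, and an integer $0<w<p$. Since $H^2(\Gamma;\mathbb Z)=0$, the action of $\Gamma$ on $O$ lifts to the universal cover of the end. Thus $\Gamma$ acts by symmetries.

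An element $\gamma\in P$ shifts $j_c$ by an integer congruent to $\iota(\gamma)$ modulo $p$. Write this integer as $\iota(\gamma)+p\,\tau(\gamma)$, which defines a homomorphism $\tau:P\to\mathbb Z$. We may change the lift by any homomorphism $\Gamma\to\langle T\rangle$. So $\tau(\mu)$ can be chosen to be any integer, while $\tau(\lambda)$ does not depend on the lift. By (3), $\gamma$ shifts heights in $L_c$ by
$$t(\gamma)=\tau(\gamma)+\frac wp\,\iota(\gamma).\tag{6}$$

**Proposition 3.2.** *If $t(s)=0$ and $t$ is not identically zero on $P$, then $M(s)$ is LO.*

*Proof.* Orient $s$ so that $\iota(s)=p$. As an element of $N$, it is a small counterclockwise loop about $c$, so $W(s)=1$. By (6), $\tau(s)=-w$. Hence $s$ acts on the cover of the end as $T^{1-w}$. By (2), it acts trivially on $L$. So $G=\pi_1(M(s))$ acts on $L$.

The group $G$ is transitive on $C$, and the stabilizer of $c$ is the cyclic group generated by the core. Since $t\not\equiv0$, the core shifts heights by a nonzero amount. So the stabilizer permutes the level sets of $h$ in $L_c$ freely. Order one level set in each orbit arbitrarily, and translate these choices by $G$. This gives $G$-invariant local orders compatible with height.

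By Theorem 2.2, $G$ acts nontrivially by order-preserving bijections of a totally ordered set. It therefore has a nontrivial left-orderable quotient. A closed orientable irreducible 3-manifold whose group has such a quotient is LO [BRW, Theorem 1.1]. ∎

The manifold $K(0)$ is irreducible [G] and has $b_1>0$, so it is LO by the same theorem of [BRW]. From now on we may assume $r\ne0$.

## 4. Fibered knots

Let $K$ be fibered, prime, and not a torus knot, and use the suspension flow. Its closed orbits on $\partial M$ are transverse to the fibers, so $\iota(\lambda)\neq0$. Orient $O$ so that $\iota(\lambda)>0$.

**Lemma 4.1.** $\tau(\lambda)=1-2g$.

*Proof.* Let $Q=\{(x,y)\in O^2:x\ne y\}$. It is homotopy equivalent to a circle, by the direction from $x$ to $y$. Holding $x$ fixed and letting $y$ tend to infinity identifies the lifts of a homeomorphism of $O$ to the universal cover $\widetilde Q$ with its lifts to the cover of the end. Under this identification, $T$ is one counterclockwise turn.

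Let $F$ be the compact fiber. The interior of $\widetilde F$ is $\widetilde\Omega$. The natural map $q:\widetilde F\to O$ is a covering of $O$ blown up at $C$, followed by the blow-down. By equivariance and compactness of $F$, this covering is injective on all sets of sufficiently small diameter. Regard $\partial F$ as a puncture. With our orientation, $\lambda$ runs counterclockwise around it.

Let $F_0\subset F$ be the complement of a thin boundary collar. Choose a nowhere-zero vector field $V$ on $F$. Let $v:\widetilde F_0\to\widetilde F$ be the lift of a sufficiently small displacement along $V$. The map
$$\Phi(z)=\bigl(q(v(z)),q(z)\bigr)\in Q$$
is $\pi_1(F)$-equivariant. A lift of $\Phi$ to $\widetilde Q$ is therefore equivariant for some lift of the action of $\pi_1(F)$. Since $\lambda$ is a product of commutators in $\pi_1(F)$, this lift agrees on $\lambda$ with the one chosen in Section 3.

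On the boundary line of $\widetilde F_0$ preserved by $\lambda$, compare $\Phi$ with
$$\Phi_0(z)=(c,q(z)).$$
A lift of $\Phi_0$ is equivariant for the lift $\lambda_0$ of $\lambda$ that shifts $j_c$ by exactly $\iota(\lambda)$. Sliding the first point along the short radial arcs of the collar gives an equivariant homotopy from $\Phi_0$ to the map defined, as above, by the radial field pointing towards the puncture.

At the puncture, the radial field has index $1$. By the Poincaré–Hopf theorem, $V$ has index $2-2g$ there. So along $\lambda$, the field $V$ makes $1-2g$ turns relative to the radial field. The chosen lift of $\lambda$ is therefore $T^{1-2g}\lambda_0$. ∎

**Proposition 4.2.** *Suppose the degeneracy slope is an integer $d>0$, and let $r\ne d$. Then $K(r)$ is LO whenever some integer $k$ satisfies*
$$0<\frac{2g-1-kr}{d-r}<1.\tag{7}$$

*Proof.* By (5), $\iota(\mu)=-1$ and $\iota(\lambda)=d$. Write $r=u/v$ in lowest terms, with $v>0$. Then $s=u\mu+v\lambda$ and $p=|vd-u|$.

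Let $x$ be the ratio in (7). Then $w=px$ is an integer with $0<w<p$, so $p\ge2$. Choose the lift with $\tau(\mu)=k$. By (6) and Lemma 4.1,
$$t(\mu)=k-x\ne0,\qquad t(\lambda)=dx-(2g-1).$$
The definition of $x$ gives $u\,t(\mu)+v\,t(\lambda)=0$. Apply Proposition 3.2. ∎

**Proof of Theorem B.** If $0\ne r<d/2$, then $|r|<d-r$. The progression $2g-1-kr$, for $k\in\mathbb Z$, therefore meets the interval $(0,d-r)$. This proves (1).

For (2) and (3), take $k=1$. Inequality (7) holds when $r<2g-1<d$ and when $d<2g-1<r$. ∎

## 5. Positive knots

**Proposition 5.1.** *Let $K$ be a prime positive fibered knot that is not a torus knot. Then its degeneracy slope is an integer $d\ge2g$.*

*Proof.* First we show that $\iota(\mu)\ne0$. For a cable knot, $\delta$ is the cabling slope, which is an integer. Otherwise the monodromy is pseudo-Anosov on the piece meeting $\partial F$. Positive knots are strongly quasipositive [R]. So the open book of $K$ supports the tight contact structure [H], and its monodromy is right-veering [HKM]. A right-veering map that is pseudo-Anosov on the boundary piece has nonzero fractional Dehn twist coefficient [HKM, §3]. Hence $\delta$ is not meridional, and $\iota(\mu)=\pm1$ by (5).

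A positive diagram with $n$ crossings gives the Wirtinger identity
$$\mu^n\lambda=\mu_n\cdots\mu_2\mu_1.\tag{8}$$
Here the $\mu_i$ are the generators of the overpassing arcs. Each is conjugate to $\mu$, and together with $\mu$ they generate $\Gamma$.

Choose a slope $s$ with $p$ large, and set
$$(w,\tau(\mu))=\begin{cases}(p-1,\,1)&\text{if }\iota(\mu)=-1,\\(1,\,0)&\text{if }\iota(\mu)=1.\end{cases}$$
In both cases $t(\mu)=1/p$ and $\gcd(w,p)=1$. So height alone orders each $L_e$, identifying it with $\frac1p\mathbb Z$. Theorem 2.2 gives a $\Gamma$-invariant order on $L$ satisfying $(*)$. We do not need $s$ to act trivially here.

The element $\mu$ acts on $L_c$ as the successor map. Hence each $\mu_i$ fixes some $c_i\in C$ and acts on $L_{c_i}$ as the successor map. It sends each block at $c_i$ to the next one, so it moves every element of $L$ upwards.

Not all $c_i$ equal $c$. Otherwise $\pi_1(M(s))$ would fix $c$ and be cyclic, which is impossible for a closed aspherical 3-manifold. Let $i$ be least such that $e:=c_i\ne c$. Let $\sigma$ be the sector at $c$ containing $e$. Choose $a_0\in L_c$ lying in $\sigma$, and let $a$ be its successor in $L_c$.

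Consecutive marks of $L_e$ lie in different sectors at $e$. So $\mu_ia$ does not lie in the sector at $e$ containing $c$. By (N), it lies in $\sigma$. By $(*)$, the mark $\pi_c(\mu_ia)$ belongs to the $T$-orbit of $a_0$. Since $\mu_ia>a>a_0$, we obtain
$$\mu_ia\ge Ta_0.$$

Put $a'=(\mu_{i-1}\cdots\mu_1)^{-1}a$. Then $a'\in L_c$ and $a'\le a$. By (8),
$$\mu^n\lambda\,a'\ \ge\ \mu_ia\ \ge\ Ta_0.$$
Comparing heights gives $t(\mu^n\lambda)\ge h(Ta_0)-h(a)=1-1/p$. By (6) and Lemma 4.1, this says
$$\frac np+\frac wp\,\iota(\lambda)-(2g-1)\ \ge\ 1-\frac1p.$$

The integers $n$, $\iota(\mu)$ and $\iota(\lambda)$ do not depend on $s$. Let $p\to\infty$. If $w=1$, the limit is $1-2g\ge1$, which is false. Hence $\iota(\mu)=-1$, $w=p-1$ and $d=\iota(\lambda)$. The limit is then $d-(2g-1)\ge1$. ∎

**Proof of Theorem A.** If $K$ is a positive torus knot and $r<2g-1$, then $K(r)$ is a Seifert fibered non-L-space, so it is LO by [BGW]. All rational surgeries on composite knots are LO [BGH2]. In the remaining case, Proposition 5.1 gives $d\ge2g$, and Proposition 4.2 applies with $k=1$. ∎

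**Remark.** Suppose the $(m,n)$-cable of a nontrivial knot $J$, with $m\ge2$, is positive and fibered. Proposition 5.1 gives $mn\ge2g$. By the genus formula for cables, $n>m(2g(J)-1)$. This contains Krishna's theorem [K] that the $(m,\pm1)$-cable of a nontrivial knot is never a positive braid knot.

**Proof of Corollary C.** All the listed knots have tunnel number one, so their surgeries have Heegaard genus at most two. Li [L] proved that an irreducible LO manifold of Heegaard genus two has a co-oriented taut foliation. L-spaces have no such foliation [OS1, B, KR2].

For $r\ge2g-1$, an irreducible $K(r)$ is thus an L-space that is neither foliated nor LO. For $r<2g-1$ it is not an L-space, and by Li's theorem it remains only to show that it is LO.

(1) L-space knots are fibered [Ni], so Theorem A applies. The $(1,1)$ L-space knots have tunnel number one and are positive braid knots [N1].

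(2) Since large surgeries are not LO, Theorem B(3) excludes $d\le2g-2$. Hence $d\ge2g$, and Theorem B(2) applies.

(3) After mirroring, $K(m)$ is a lens space for some integer $m>0$. Suppose $K$ is hyperbolic. Then $|m-d|\le1$, by property (a). Greene's bound $2g\le m-\sqrt m$ [Gr] gives $d\ge m-1\ge2g$, so Theorem B(2) applies.

A nonhyperbolic knot with a lens space surgery is a torus knot or a cable of one [BL]. Its surgeries are graph manifolds, for which the conjecture is known [BC, HRRW]. ∎

## 6. Small slopes

**Proof of Theorem D.** Write $r=u/v\neq0$ in lowest terms, with $v>0$. If $K$ is a torus knot and $|r|<1$, then $K(r)$ is a Seifert fibered non-L-space, so it is LO.

Let $K$ be hyperbolic. Use the suspension flow if $K$ is fibered, and the flow from (GM) otherwise. In both cases $\iota(\lambda)\ne0$. We first check that $p>|u|$.

- If $\iota(\mu)=0$, then $p=v|\iota(\lambda)|\ge v>|u|$.
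- If $\iota(\mu)=\pm1$, then $p\ge v|\iota(\lambda)|-|u|$. This exceeds $|u|$ when $|r|<1/2$. For fibered knots, $|\iota(\lambda)|\ge2$ by [KR1, Theorem 4.5], so $|r|<1$ suffices.

The equation $t(s)=0$ reads
$$w=-\operatorname{sign}(\iota(s))\,\bigl(u\,\tau(\mu)+v\,\tau(\lambda)\bigr).$$
Since $\tau(\mu)$ is an arbitrary integer, we can solve it with $1\le w\le|u|<p$. If $\iota(\mu)=\pm1$, then $t(\mu)=\tau(\mu)\pm w/p$ is not an integer. If $\iota(\mu)=0$, then $t(\lambda)=\tau(\lambda)\pm w/v$ is not an integer. In both cases Proposition 3.2 applies.

Finally, let $K$ be a satellite. Choose a companion $J$ that is hyperbolic or a torus knot, and let $\omega$ be the winding number. If $K$ is fibered, so is $J$. The slope $r$ is not an integer, so it is not a cabling slope. We use two facts from [BGH2, §§1–2].

- If $\omega=0$, then $K(r)$ is LO.
- If $\omega\neq0$, the companion torus is incompressible in $K(r)$, and $J(r/\omega^2)$ is LO, then $K(r)$ is LO.

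If the companion torus compresses, then the surgered pattern is a solid torus by the theorem of Gabai and Scharlemann recalled there, and $K(r)=J(r/\omega^2)$. Since $|r/\omega^2|\le|r|$, the result for $J$ completes the proof. ∎
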